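# Quasi-periodic forcing truncates the period-doubling cascade: rigidity and the universal scaling law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the quasi-periodically forced logistic map undergoes only finitely many doublings of invariant curves before the onset of chaos, for every irrational frequency and every non-zero amplitude. This follows from a rigidity theorem for non-autonomous quadratic maps. We also count the doublings. For any analytic unimodal family with a transversal cascade, any smooth forcing of amplitude $\varepsilon$ that is non-constant to first order, and almost every frequency, their number is asymptotic to $\log(1/|\varepsilon|)/\log\alpha^2$. Here $\alpha=2.5029\ldots$ is Feigenbaum's spatial constant.

## 1. Introduction

Let $F(\theta,x)=(\theta+\omega,f_\theta(x))$, where $\theta\in\mathbb T=\mathbb R/\mathbb Z$, $\omega$ is irrational and each $f_\theta$ is unimodal. The basic examples are the forced logistic maps
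$$f_\theta(x)=ax(1-x)+\varepsilon\cos2\pi\theta,\qquad f_\theta(x)=a(1+\varepsilon\cos2\pi\theta)\,x(1-x),\tag{1}$$
with $a>0$, and $|\varepsilon|<1$ in the second case.

### Previous results

In 1983, Kaneko [K] and Arnéodo, Coullet and Spiegel [ACS] observed numerically that for $\varepsilon\ne0$ the attracting curve doubles only finitely often before chaos sets in. Kuznetsov and Pikovsky [KP] gave a non-rigorous linearized renormalization analysis. It predicts that the scaling as $\varepsilon\to0$ depends on the binary digits of $\omega$; see also [IK].

Rigorous results concern a fixed period and $\varepsilon\to0$. Individual doublings are described by quasi-periodic bifurcation theory [BHTB]. Rabassa, Jorba and Tatjer [RJT] introduced a renormalization operator for forced maps in order to understand the truncation. Assuming a conjecture on this operator, they constructed curves of reducibility loss at the superstable parameters; see also [JRT]. Their asymptotic results rest on further conjectures. To my knowledge, neither the truncation nor a scaling law for it has been proved.

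### Definitions

Let $f_*(x)=c_*-x^2$, with $c_*=1.40115\ldots$, be the Feigenbaum polynomial. The sign of $f_*^j(0)$ is $(-1)^{\nu(j)}$, where $\nu$ is the 2-adic valuation.

Consider even unimodal maps $f_\theta$ with maximum at $0$. We allow $\theta\in\mathbb T$, or $\theta\in\mathbb Z$ with $\omega=1$. Put
$$f_\theta^j=f_{\theta+(j-1)\omega}\circ\dots\circ f_\theta,\qquad v_j(\theta)=f^j_{\theta-j\omega}(0).$$
The system has **depth at least $n$** if
$$\inf_\theta\,(-1)^{\nu(j)}v_j(\theta)>0\qquad\text{for }1\le j<2^n.$$
Evenness is no restriction for analytic maps with a quadratic maximum, since it holds in the fibre coordinate $\pm\sqrt{\max f_\theta-f_\theta(x)}$. We call $\mathbb T\times\{0\}$ the critical circle.

A **doubling cycle** of period $2^n$ is a family of disjoint continuous graphs $x_j$, $j\in\mathbb Z/2^n$, with $f_\theta(x_j(\theta))=x_{j+1}(\theta+\omega)$, ordered like the critical orbit of the superstable map of period $2^n$ in the unforced cascade.

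Repelling doubling cycles of all periods persist deep in the chaotic region, so one must specify which cycles belong to the cascade. A doubling cycle is a **cascade cycle** if at least one of the following holds.

1. $F$ has zero topological entropy on its set of bounded orbits.
2. The cycle is attracting, and the component of its basin containing $x_0$ contains the critical circle.

Under condition 1, every cycle of disjoint curves is a doubling cycle, by the entropy bound for patterns [AMM] and the classical list of unimodal patterns of zero entropy.

### New results

**Theorem A (rigidity).** *There is an absolute constant $C$ with the following property. If $(c_k)_{k\in\mathbb Z}$ is a bounded real sequence and the maps $c_k-x^2$ have depth at least $n\ge2$, then*
$$\sup_k|c_k-c_*|\le C\cdot3.4^{-n}.$$

The forcing here is arbitrary, and no smallness is assumed. The infimum in the definition of depth is needed: $c_k=c_*e^{-2^k}$ gives all the Feigenbaum signs.

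**Theorem B (truncation).** *Let $\omega$ be irrational and $c:\mathbb T\to\mathbb R$ continuous. If $f_\theta(x)=c(\theta)-x^2$ has a cascade cycle of period $2^n$, $n\ge4$, then $\|c-c_*\|_\infty\le C\cdot3.4^{-n}$, with $C$ absolute. Thus every non-constant forcing truncates the cascade.*

*For both families (1) and every $\varepsilon\neq0$, the periods of cascade cycles are bounded uniformly in $a$.*

For the scaling law, consider a family $f_{a,\varepsilon,\theta}$ of unimodal maps of a compact interval into its interior, with a quadratic maximum. Assume that:

- the family is real, holomorphic in $(a,\varepsilon,x)$ on a fixed complex neighbourhood, and $C^\infty$ in $\theta$;
- $f_{a,0}$ is independent of $\theta$ and crosses the stable manifold of the Feigenbaum fixed point transversally at $a=a_*$;
- $\partial_\varepsilon f$ at $(a_*,0)$ is not independent of $\theta$.

Let $N(\varepsilon)$ be the largest $n$ such that a cascade cycle of period $2^n$ exists for some $a$ in a fixed, sufficiently small neighbourhood of $a_*$. With $z_0$ the critical point of $f_{a_*,0}$, define the linear response
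$$R_n=\alpha^n\operatorname*{osc}_\theta\ \partial_\varepsilon f^{2^n}_{a_*,\varepsilon,\theta}(z_0)\big|_{\varepsilon=0}.$$
Call $\omega$ **degenerate** if $R_n=O(3.25^n)$.

**Theorem C (scaling law).**

*(a) If $\omega$ is irrational and non-degenerate, then as $\varepsilon\to0$,*
$$N(\varepsilon)=\max\{n:|\varepsilon|R_n\le1\}+O(1),\qquad\text{and}\qquad N(\varepsilon)\asymp\log\frac1{|\varepsilon|}.$$
*Every period $2^n$ with $n\le N(\varepsilon)-O(1)$ is realized by a cycle satisfying both conditions 1 and 2.*

*(b) Almost every $\omega$ is non-degenerate and satisfies*
$$\lim_{\varepsilon\to0}\frac{N(\varepsilon)}{\log(1/|\varepsilon|)}=\frac1{\log\alpha^2}.\tag{2}$$

*(c) For the families (1), every irrational $\omega$ is non-degenerate, and $a$ may range over all of $(0,\infty)$. Formula (2) holds for every $\omega$ that is normal in base 2.*

So each further doubling requires, on average, reducing the amplitude by the universal factor $\alpha^2=6.2645\ldots$.

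The theorems do not describe the attractor after the last doubling. Nor do they exclude attracting cycles of high period that satisfy neither condition 1 nor condition 2.

**Method.** The usual proof of real a priori bounds fails for forced maps, because an orbit never returns to its fibre. We prove much weaker bounds, and show that they suffice for a pullback argument with Sobolev maps in place of quasiconformal ones (§4). We then construct an invariant cone for the forced renormalization operator, with expansion between $3.4$ and $9.3$ at every frequency (§5). Since $9.3<3.4^2$, linear response is accurate up to constants (§7). The exponent $\alpha^2$ comes from extending $e^{2\pi i\omega}$ into the unit disc and applying the mean value property (§8).

## 2. Results used

We use the Koebe principle, kneading theory [MS] and basic quasiconformal theory freely. Put $\lambda=1/\alpha$ and $\delta=4.6692\ldots$. Let $g(x)=\phi(x^2)$ be the Feigenbaum fixed point, so that
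$$\phi(t)=-\alpha\,\phi(p(t)),\qquad p(t)=\phi(\lambda^2t)^2 .$$

**(Q1) Convergence of renormalization** [MS, Mc, Ly, FMP]. The map $g$ has a real-symmetric quadratic-like restriction to a domain $U\supset[-1,1]$, hybrid equivalent to $f_*$.

Let $f$ be an even analytic unimodal map with a quadratic maximum and the kneading sequence of $f_*$. Its postcritical Cantor set has bounded geometry. After a linear change of $x$, the functions
$$\phi_m(x^2)=(-\alpha)^mf^{2^m}(\lambda^mx)$$
converge to $g$ near $\overline U$. Moreover $\max_{i\le2^m}\operatorname{diam}f^i(\lambda^mU)\to0$.

**(Q2) Hyperbolicity** [La, Ly, FMP]. Let $f_a$ cross the stable manifold transversally at $a_*$, as the logistic family does. Then $\|\partial_a\phi_m\|\asymp\delta^m$ at $a_*$. Every infinitesimal perturbation of $f_{a_*}$ is a multiple of $\partial_af$ plus a perturbation whose effect on $\phi_m$ is bounded in $m$.

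Let $\hat\phi$ be a point of the local unstable manifold. By the inclination lemma there are $a_n\to a_*$ with $\phi_n(a_n)\to\hat\phi$. If $\hat\phi$ is close to $\phi$, then so are the $\phi_l(a_n)$ for all $l$ from a fixed level up to $n$. Superstable maps of the cascade accumulate at $\phi$ along the unstable manifold.

**(Q3) Area** (Dudko and Sutherland [DS]). The Julia set of $g$ has zero area. Within a fixed neighbourhood of $0$, the set of points whose orbit enters $\{|z|<\lambda^m\}$ has area exponentially small in $m$.

**(Q4) Numerical values.** Lanford's theorem [La] determines $\phi$ rigorously to any prescribed accuracy (see [HS]):
$$\phi(t)=1-1.527633t+0.104815t^2+0.026706t^3-0.003527t^4+0.0000816t^5+0.0000253t^6-0.0000026t^7+\cdots$$
Put $\chi=\phi/\phi'$ and $r=1/p'$. We need only the following consequences:
$$\chi(0)=-0.6546\ldots,\quad\chi(1)=0.3192\ldots,\quad|p(1)-0.576|<0.001,$$
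$$|r(0)+2.050|<0.002,\qquad|r(1)+2.766|<0.002,$$
and, on $[0,1]$,
$$0.361\le-p'\le0.49,\qquad0\le p''\le0.13,\qquad|r''|\le0.72,\qquad|\chi''|\le0.36.$$
For the bound on $r''$, use $r''=2p''^2/p'^3-p'''/p'^2$ and $-0.01\le p'''\le0$. For the last bound, use
$$\chi''=\phi''/|\phi'|-\phi\,\big(\phi'''/\phi'^2+2\phi''^2/|\phi'|^3\big)$$
with $-0.4\le\phi\le1$, $1.25\le-\phi'\le1.53$, $0.2\le\phi''\le0.331$ and $0\le\phi'''\le0.161$.

The published proofs of (Q3) and (Q4) are computer-assisted. No further machine computation is used.

## 3. Combinatorics

**Lemma 1.** *If the depth is at least $n$, the points $\pm v_j(\theta)$, $0\le j\le2^{n-3}$, are ordered as they are for $f_*$.*

*Proof.* Let $i<j$ and $m=\nu(j-i)$. Choose $1\le l\le2^{m+2}$ with $\nu(i+l)=m+1$. Then $\nu(j+l)=m$ and $j+l\le5j<2^n$. So the itineraries of $v_{i+1}$ and $v_{j+1}$ differ within the range where the signs are prescribed. This determines their order, and hence that of $|v_i|$ and $|v_j|$. ∎

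For a level $m$, write $y_i=(-1)^mv_{i2^m}$. In the Feigenbaum order,
$$y_2<y_6<0<y_4<-y_2<y_3<y_5<y_1,$$
all $y_i$ lie in $[y_2,y_1]$, and $y_i\ge y_3$ for odd $i$.

**Lemma 2.** *A system with a cascade cycle of period $2^n$ has depth at least $n-2$.*

*Proof.* The curve $x_1$ is the top one, so $|x_0|<|x_j|$ for $0<j<2^n$. Hence $x_j$ has the sign of $x_j-x_0$, which is $(-1)^{\nu(j)}$.

Under condition 2, let $B_j$ be the basin component containing $x_j$. These sets are disjoint and $F(B_j)\subset B_{j+1}$. For $j\ne0$, the connected set $B_j$ misses the critical circle and contains both $v_j$ and $x_j$. So $v_j$ and $x_j$ have the same sign.

Under condition 1, suppose that $(-1)^mv_j\le0$ somewhere, where $j=i2^m<2^{n-2}$ and $i$ is odd. Multiply the coordinate by $(-1)^m$. Put $G=F^{2^m}$ and $Y_l=(-1)^mx_{l2^m}$. Since $m\le n-3$,
$$Y_6<-|Y_0|\le|Y_0|<Y_4<Y_3<Y_5,\qquad Y_i\ge Y_3.$$
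Let $M=[Y_4,Y_3]$ and $M'=[Y_3,Y_5]$, and let $J$ be the interval between $0$ and $Y_0$. In every fibre, $G(M)\supset M\cup M'$ and $G(M')\supset J$. On a non-empty open set of fibres we also have $G^i(J)\supset M$.

An orbit of the base rotation visits this open set at a sequence of times of positive density, which we may take at least $i+2$ apart. At each of these times we can prescribe independently whether an orbit lies in $J$ or in $M$. These two bands are a positive distance apart. So the entropy is positive, a contradiction. ∎

## 4. Qualitative rigidity

In this section $f_k(x)=c_k-x^2$, $k\in\mathbb Z$, is a bounded sequence of depth at least $n\ge2$. The signs of $v_2$ and $v_3$ give
$$c_k<c_{k-1}^2<c_k+\sqrt{c_{k+1}}.$$
Taking the infimum, which is positive, and the supremum, we get $1\le c_k\le2$.

### Weak real bounds

The *intervals of level $m$* in a fibre are those with endpoints $v_j$ and $v_{j+2^m}$, for $1\le j\le2^m$. Each consists of two intervals of level $m+1$ and a gap.

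**Lemma 3.** *For $m\le n-6$, these three pieces have length at least $e^{-C(m+1)^2}$.*

*Proof.* Put $q=2^m$ and $y_i=(-1)^mv_{iq}(k)$, allowing fractional $i$ when $iq$ is an integer. One prime denotes evaluation in the fibre $k+q$, and two primes in the fibre $k+2q$.

Let $\mathcal T=(y'_{1/2},y'_{3/4})$. Here $y'_{3/4}=+\infty$ if $m=1$, and $\mathcal T=\mathbb R$ if $m=0$. By Lemma 1, $\mathcal T$ contains none of the points $(-1)^mv_j(k+q)$ with $0<j<q$. So $\mathcal T$ can be pulled back diffeomorphically along the critical orbit for up to $q-1$ steps.

Subtracting the last of these inverse branches from $c_k$ gives a decreasing function $\psi$ on $\mathcal T$, with non-negative Schwarzian derivative, such that
$$\psi(y'_{i+1})=y_i^2\qquad(i=0,1,2,3,\ \text{and }i=\tfrac32\text{ if }m\ge1).$$
Indeed, for these $i$ and $0<l<q$, the valuations of $iq+l$ and $l$ have the same parity.

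*Space.* For $m\ge1$ let $\Gamma_m=\sup_ky_1/y_{3/4}$. Then $\Gamma_1=0$ and $\Gamma_{m+1}=\sup_k|y_2/y_{3/2}|$. The map $\psi$ does not increase the hyperbolic length of $[0,y_1']$ in $(-y_1',y'_{3/4})$, and $\psi(y_1')=0$. Therefore
$$\frac{\psi(-y_1')}{\psi(-y_1')-\psi(0)}\le\frac2{1-\Gamma_m}.$$
Also $y_2^2=\psi(y_3')<\psi(0)$ and $y_{3/2}^2=\psi(y'_{5/2})>\psi(-y_1')$. Thus $\Gamma_{m+1}^2\le(1+\Gamma_m)/2$, and by induction
$$1-\Gamma_m\ge4^{1-m}.$$
Both components of $\mathcal T\setminus[y_2',y_1']$ therefore have length at least $4^{-m}y_1'$. By Koebe, all the inverse branches above have distortion at most $K=C^{m+1}$ on $[y_2',y_1']$.

*Ratios.* Put $\gamma=|y_2|/y_1$. The distortion bound, used at $k$ and at $k+q$, gives
$$\gamma^2=\frac{\psi(y_3')}{\psi(y_2')}\ge\frac{y_1'-y_3'}{2Ky_1'},\qquad 2\,\frac{y_1'-y_3'}{y_1'}\ge1-\Big(\frac{y_3'}{y_1'}\Big)^2\ge\frac{\gamma''}{2K}.$$
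So $\gamma^2\ge\gamma''/(8K^2)$. Since $\inf\gamma>0$, it follows that $\inf\gamma\ge1/(8K^2)$. The second inequality now bounds $(y_1-y_3)/y_1$ from below. Finally,
$$y_3-y_4\ge(1-\Gamma_{m+2})y_3\ge4^{-m-1}|y_2|.$$

Each of the three pieces of $[y_2,y_1]$ therefore has relative length at least $C^{-m-1}$. The distortion bound transfers this to all intervals of level $m$. Multiplying over the levels proves the lemma. ∎

### An area estimate

Write $\mathbb D_R=\{|z|<R\}$ and $\ell(s)=\log(2+1/s)$.

**Lemma 4.** *For every $R$,*
$$\int_{f_*^{-N}(\mathbb D_R)}\ell\big(|\operatorname{Im}f_*^N|\big)^5\,dA\longrightarrow0\qquad(N\to\infty).$$

*Proof.* Quasiconformal maps distort distances and areas by at most a power. So (Q3) transfers to $f_*$: near $0$, the points whose orbit enters $\mathbb D_s$ have area $O(s^\kappa)$ for some $\kappa>0$. A fixed iterate of a neighbourhood of $0$ covers any given bounded set, so the same bound holds globally.

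Let $P$ be the postcritical set. By bounded geometry and Koebe, a point within $C^{-m}$ of $P$ has an iterate of modulus $O(\lambda^m)$. So the points whose orbit comes within $10\sqrt s$ of $P$ have area $O(s^{\kappa'})$.

Cover the remaining part of the strip $\mathbb D_R\cap\{|\operatorname{Im}w|<s\}$ by disjoint squares of side $\sqrt s$ centred on $\mathbb R$. All inverse branches of $f_*^N$ have bounded distortion on these squares. Hence the preimage of this part has area $O(\sqrt s)$.

It follows that the square of the integrand has integral bounded uniformly in $N$. The area of $f_*^{-N}(\mathbb D_R)$ tends to $0$, because the filled Julia set has zero area. Apply Cauchy–Schwarz. ∎

### A Sobolev extension

Lemma 3 is too weak to give quasisymmetry. It does give a variant of the Beurling–Ahlfors extension with controlled energy. The use of the energy of the inverse map in place of dilatation is familiar from [AIMO].

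**Lemma 5.** *Let $b$ be an increasing Lipschitz homeomorphism of $\mathbb R$, equal to the identity outside $[-3,3]$, such that*
$$b(x')-b(x)\ge s\quad\Longrightarrow\quad x'-x\ge e^{-C_0\ell(s)^2}.\tag{3}$$
*Then $b$ has a Lipschitz extension $E:\mathbb C\to\mathbb C$ that commutes with conjugation, maps the open upper half-plane into itself, and is the identity outside $\mathbb D_5$. It satisfies $E(\mathbb D_5)\subset\mathbb D_C$ and, for each square $Q=[a,a+s]\times[s,2s]$,*
$$\int_{\mathbb D_5\cap E^{-1}(Q)}|\nabla E|^2\le C\ell(s)^5s^2 .$$
*The constant $C$ depends only on $C_0$.*

*Proof.* For $y>0$ put
$$A(x,y)=\frac1{2y}\int_{x-y}^{x+y}b(t)\,dt,\qquad B(x,y)=\frac12\int e^{-|x-t|/y}\,db(t).$$
Let $E=\zeta\cdot(A+iB)+(1-\zeta)z$, where $\zeta$ is a smooth cutoff equal to $1$ on $\mathbb D_4$ and supported in $\mathbb D_5$. Extend by reflection. Only the energy bound needs proof.

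On $4\le|z|\le5$ the gradient is bounded, $\operatorname{Im}E\asymp y$, and $\operatorname{Re}E=x$ for $y<1/2$. This region contributes $O(s^2)$.

Now let $z=x+iy\in\mathbb D_4\cap E^{-1}(Q)$, so that $s\le B\le2s$. Choose $L=C\ell(s)$ such that
$$\int_{|x-t|>Ly}\Big(1+\frac{|x-t|}y\Big)e^{-|x-t|/y}\,db(t)\le s.$$
This is possible because $db$ is at most Lebesgue measure plus a measure of mass $6$. We obtain
$$b(x+y)-b(x-y)\le Cs,\qquad b(x+Ly)-b(x-Ly)\ge s,\qquad|\nabla E|\le CLs/y.\tag{4}$$
By (3) and the second inequality, $y\ge e^{-CL^2}$.

Fix $y$. The first inequality gives $|b(x)-A|\le Cs$, so all admissible $x$ lie in one interval of $db$-mass $O(s)$. By the second inequality, a $2Ly$-separated set of admissible $x$ has boundedly many elements. The admissible $x$ therefore have measure $O(Ly)$. The energy is at most
$$C\int_{e^{-CL^2}}^4(Ls/y)^2\,Ly\,dy\le CL^5s^2.\qquad∎$$

### The pullback argument

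**Proposition 6.** *For every $\eta>0$ there is $n$ such that depth at least $n$ implies $\sup_k|c_k-c_*|\le\eta$.*

*Proof.* We adapt the pullback argument of Thurston and Sullivan. Put $M=n-6$ and $N=2^M$, and fix $k$. Let $b$ be the piecewise affine map that sends $v_j(k+N)$ to $f_*^j(0)$ for $1\le j\le2N$ and is the identity outside $[-3,3]$. It is increasing by Lemma 1.

We check (3) with an absolute constant. Given $s$, choose $m\le C\ell(s)$ such that the level $m$ intervals of $f_*$ are shorter than $s/4$. Suppose $m\le M$. An interval of length $s$ then either contains one of these intervals, or has half its length in one complementary component. In both cases Lemma 3 bounds the length of its $b$-preimage from below as required. If $m>M$, the slope of $b$ is everywhere at most $e^{Cm^2}$, and (3) again holds.

Let $E_0$ be the extension from Lemma 5. For $0\le i<N$ define
$$E_{i+1}(z)=\sqrt{c_*-E_i\big(f_{k+N-i-1}(z)\big)},$$
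taking the root in the same quadrant as $z$. Inductively, $E_i$ is continuous, preserves both half-planes, is increasing on $\mathbb R$, and sends $v_j(k+N-i)$ to $f_*^j(0)$ for $1\le j\le2N-i$. In particular it matches the critical values, so the next lift is well defined. We obtain
$$f_*^N\circ E_N=E_0\circ f_k^N,\qquad E_N(c_{k-1})=c_*.$$
The map $E_N$ is odd, and it is locally Lipschitz off a finite set. It is holomorphic outside $Z=(f_k^N)^{-1}(\overline{\mathbb D}_5)$, and equals $z+O(1/z)$ at infinity.

On each component of $(f_k^N)^{-1}(\mathbb C\setminus\mathbb R)$ we have $E_N=\iota\circ E_0\circ f_k^N$, where $\iota$ is an inverse branch of $f_*^N$ on a half-plane. Different components give different branches, since the lifts preserve itineraries with respect to the two half-planes.

Tile the half-planes by dyadic squares $Q$ as in Lemma 5 and their reflections, and let $s_Q$ be the side of $Q$. Conformal invariance of energy, Koebe's theorem on each $Q$, and Lemma 5 give
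$$\int_Z|\nabla E_N|^2\le C\sum_{Q\subset\mathbb D_R}\ell(s_Q)^5\operatorname{area}f_*^{-N}(Q),$$
with $R$ absolute. By Lemma 4 this tends to $0$ as $n\to\infty$, uniformly in the sequence and in $k$.

Thus $E_N\in W^{1,2}_{\rm loc}$, and
$$\|\nabla(E_N-z)\|_{L^2(\mathbb C)}=2\|\bar\partial E_N\|_{L^2(\mathbb C)}\to0.$$
Since $E_N-z$ is odd, it tends to $0$ in $W^{1,2}_{\rm loc}$. Its trace therefore tends to $0$ in $L^2_{\rm loc}(\mathbb R)$. As $E_N$ is increasing on $\mathbb R$, the convergence is locally uniform there. Evaluating at $c_{k-1}$ finishes the proof. ∎

## 5. The forced renormalization operator

Let $\Omega$ be a thin stadium around $[0,1]$, so that $\lambda^2t$ and $p(t)$ map $\Omega$ into the stadium of half the width. For bounded $\Phi(\theta,t)$, holomorphic in $t\in\Omega$ and close to $\phi$, define
$$\mathcal R\Phi(\theta,t)=-\alpha\,\Phi\big(\theta+\tau,\Phi(\theta,\lambda^2t)^2\big).$$
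Here $\tau$ is the rotation of the base, which doubles at each step. This is the operator of [RJT], restricted to even maps and with a fixed rescaling. It is holomorphic near $\phi$, with bounds independent of $\tau$.

We identify a perturbation $\phi'V$ with $V$, as Eckmann and Epstein do in their cone argument for unforced maps [EE]. If $T$ denotes translation by $\tau$, the derivative of $\mathcal R$ at $\phi$ is
$$L_TV(t)=\alpha^2V(\lambda^2t)+r(t)\,TV(p(t)).$$
In this formula we also allow $T$ to be any operator of norm at most $1$ on a complex Banach space, for example a number in the closed unit disc.

### An invariant cone

Infinitesimal rescalings of the fibres give the vectors
$$W_T\sigma=\chi(t)T\sigma-2t\sigma .$$
The fixed point equation gives $L_TW_T=W_{T^2}$. Also
$$W_T\sigma(0)-W_T\sigma(1)=\big(2-(\chi(1)-\chi(0))T\big)\sigma,$$
and this operator has an inverse of norm at most $1/1.026$. Hence $V$ decomposes uniquely as
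$$V=u+w(t)+W_T\sigma,\qquad w(0)=w(1)=0,$$
with $u$ and $\sigma$ independent of $t$. For a small constant $\eta_0$, put
$$s=\max\big(\|w''\|_{[0,1]},\ \|\sigma\|,\ \eta_0\|V\|_\Omega\big),\qquad|V|=\max(\|u\|,s).$$
This norm is equivalent to $\|V\|_\Omega$, uniformly in $T$. An image vector $V^+$ is decomposed using $T^2$.

The **cone** is $\{s\le\frac23\|u\|\}$, and the **narrow cone** is $\{s\le0.64\|u\|\}$. In the cone we have $\|V(0)\|\asymp|V|$, because $V(0)=u+\chi(0)T\sigma$.

**Lemma 7.** *The following hold for $L_T$, and for every operator sufficiently close to it, uniformly in $T$.*

1. *$|V^+|\le9.3|V|$ for all $V$.*
2. *If $V$ is in the cone, then $V^+$ is in the narrow cone and $|V^+|\ge3.4|V|$.*
3. *A sequence of successive images that stays outside the cone is $O(3.25^n)$.*

*Proof.* Put $Z=L_T(u+w)$. Since $p(0)=1$,
$$Z(0)=\alpha^2u+r(0)Tu,$$
$$Z(0)-Z(1)=(r(0)-r(1))Tu-\alpha^2w(\lambda^2)-r(1)Tw(p(1)),$$
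$$Z''=\lambda^2w''(\lambda^2t)+T\Big[r''\,(u+w\circ p)-\frac{p''}{p'}\,w'\circ p+p'\,w''\circ p\Big].$$
On $[0,1]$ we have $\|w(t)\|\le\frac12t(1-t)\|w''\|$ and $\|w'\|\le\frac12\|w''\|$. By (Q4), the difference $\Delta=\sigma^+-\sigma$ satisfies
$$\|\Delta\|\le\frac{0.72\|u\|+0.759\|w''\|}{1.026}\le0.71\|u\|+0.74\|w''\|.$$
Now $u^+=Z(0)-\chi(0)T^2\Delta$ and $(w^+)''=Z''-\chi''T^2\Delta$. Thus
$$\|u^+-\alpha^2u\|\le2.518\|u\|+0.49\|w''\|,\qquad\|(w^+)''\|\le0.98\|u\|+1.2\|w''\|.$$
The two-constants theorem gives $\|V^+\|_\Omega\le\frac12\|V\|_\Omega+C\|V\|_{[0,1]}$. For small $\eta_0$ we therefore have, with room for a perturbation of the operator,
$$\|u^+-\alpha^2u\|\le2.52\|u\|+0.5s,\qquad s^+\le\|u\|+1.75s.$$

Since $\alpha^2=6.2645\ldots$, assertion 1 follows. In the cone, $\|u^+\|\ge3.41\|u\|$ and $s^+\le2.17\|u\|$, which gives assertion 2. Outside the cone, $|V|\le1.5s$ and $s^+\le3.25s$, which gives assertion 3. ∎

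By averaging the derivative along a segment, Lemma 7 also applies to the difference of two orbits of $\mathcal R$ near $\phi$.

### Leaving along the cone ends the cascade

Let $\phi_m\to\phi$ be as in (Q1). Let $\Phi_m$ be the $m$-th renormalization of a real forced system, and put $X_m=\Phi_m-\phi_m$.

**Lemma 8.** *For every sufficiently small $\eta>0$ there is $n_0$ with the following property. Suppose that $\phi_l$ is $\eta$-close to $\phi$ for all $l\ge m$, and that $X_m$ is in the cone with $\eta\le|X_m|\le10\eta$. Then the system has depth less than $m+n_0$.*

*Proof. Step 1: the geometry changes by a definite amount.* The ratio $v_2/v_1$ is invariant under rescalings of the fibres and equals $-\lambda$ at $\phi$. Its derivative at $\phi$ in the direction $V$ is
$$2\phi'(0)\phi'(1)\,T^{-2}u+\big(\phi'(1)+\lambda\phi'(0)\big)T^{-1}u .$$
The two coefficients are $3.82\ldots$ and $-1.86\ldots$, so this has norm at least $1.9\|u\|$.

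Fix a small $\eta_1$ and let $\eta\ll\eta_1$. By Lemma 7 there is $l\asymp\log(\eta_1/\eta)$ such that $X_{m+l}$ is in the cone and has norm between $\eta_1$ and $10\eta_1$. The error in the linear approximation of $v_2/v_1$ is $O(\eta_1^2+\eta)$. So, in some fibre, the critical iterates of $\Phi_m$ satisfy
$$|v_{2^{l+1}}/v_{2^l}+\lambda|\ge\eta_1.\tag{5}$$

*Step 2: large depth prevents this.* By (Q1) there is a fixed $j$ such that the maps $\Phi_{m+j}(\theta,x^2)$ extend to $U$ and are $O(\eta)$-close to $g$ there. We may assume $l\ge j$. Restrict these maps to the base orbit through the fibre in (5), obtaining a sequence $G_k$.

We straighten as in [DH]. After shrinking $U$ slightly, extend $g$ to a smooth real-symmetric quasiregular map $\tilde g$ of degree two. Choose it equal to $-z^2$ near infinity, and such that every point outside the Julia set of $g$ escapes. Put
$$\tilde G_k=\tilde g+\zeta\,(G_k-g),$$
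where the real-symmetric cutoff $\zeta$ is supported in $U$ and equals $1$ near the Julia set.

For small $\eta$, orbits of $(\tilde G_k)$ meet the non-conformal region boundedly many times. Pull back the standard conformal structure from infinity, and keep it standard on non-escaping points. Integrating gives uniformly quasiconformal real-symmetric maps $H_k$, with $H_k(0)=0$ and $H_k(z)\sim z$ at infinity, such that
$$H_{k+1}\circ\tilde G_k\circ H_k^{-1}(z)=c_k-z^2.$$
The same construction gives a map $H$ conjugating $\tilde g$ to $f_*$.

Suppose the original depth is at least $m+n_0$. By Lemma 1, the first $2^{n_0-j-3}$ critical iterates of $(G_k)$ satisfy $|v_i|\le v_1$, so they stay where $\zeta=1$. Hence $(c_k)$ has depth at least $n_0-j-3$.

If the lemma fails for this $\eta$, let $n_0\to\infty$ and pass to a limit for each $k$, with $l$ fixed. By Proposition 6, the limit has $c_k\equiv c_*$. So the maps $h_k=H_k^{-1}\circ H$ conjugate $\tilde g$ to $(\tilde G_k)$.

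Near infinity, $h_k(z)/z$ is uniformly bounded away from $0$ and $\infty$, and $h_{k+1}(-z^2)=-h_k(z)^2$. This forces $h_k$ to be the identity there. Outside a small fixed neighbourhood of the Julia set, $h_k$ is obtained from the identity by boundedly many unbranched lifts, so its dilatation is $1+O(\eta)$. All further lifts are holomorphic, and the Julia set has zero area. Thus $h_k$ is $(1+O(\eta))$-quasiconformal on $\mathbb C$.

The map $h_k$ fixes $0$ and matches the critical orbits. For $g$, the ratio in (5) equals $-\lambda$. For $(G_k)$ it is therefore $-\lambda+o(1)$ as $\eta\to0$, uniformly in $l$. For small $\eta$ this contradicts (5). ∎

## 6. Proofs of Theorems A and B

Let $f$ be an unforced map with non-periodic critical orbit $z_j$, and put
$$S_n^H(\rho)=\alpha^nDf^{2^n-1}(z_1)\sum_{0\le j<2^n}\frac{H(z_j)}{Df^j(z_1)}\,\rho^j.\tag{6}$$
Perturbing $f$ by $h(\theta)H(x)$ changes $\alpha^nf_\theta^{2^n}(z_0)$, to first order, by $S^H_n(T)h$. Here $T$ is translation by $\omega$.

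**Lemma 9.** *Let $V_n$ be the derivative of the $n$-th renormalization at $f_*$ in the direction of a bounded perturbation $h(\theta)$ of $c_*$. For all large $n$, independently of $h$ and $\omega$, the vector $V_n$ is in the narrow cone and $|V_n|\ge\|h\|$.*

*Proof.* Write $f=f_*$. We first find an even real polynomial $H$ such that, for large $n$,
$$\|S_n^H(T)h\|\ge C^{-1}3.4^n\|h\|.\tag{7}$$

Fix a large $m$. Apply the perturbation $h$ only to the first map in each block of $2^m$ iterates. This changes $\phi_m$ by a non-zero constant times $h\phi_m'$, which lies in the narrow cone.

For large $l$, consider the sets $f^j(\lambda^lU)$ with $j<2^l$, in the coordinate of (Q1). In the variable $z^2$, those with $2^m\mid j$ lie in a disc, and the others lie in a half-plane at positive distance from that disc. By Runge's theorem, an even real polynomial $H$ can be arbitrarily close to $1$ on the first family and to $0$ on the second. The level $l$ image of $hH$ is then as close as we wish, relative to $\|h\|$, to that of the block perturbation. Lemma 7 gives (7).

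Next we compare $H$ with $1$, using a forced version of Lyubich's splitting into horizontal and vertical directions [Ly]. Let $\zeta$ be a radial cutoff, equal to $1$ on $\mathbb D_3$ and supported in $\mathbb D_4$. Put
$$\mu=-H\,\bar\partial\zeta/f',\qquad\mu_\theta=\sum_{j\ge0}h(\theta+j\omega)\,(f^j)^*\mu,$$
where $f^*\mu=(\mu\circ f)\,\overline{f'}/f'$. The terms have disjoint supports in $\mathbb D_4$, so $\|\mu_\theta\|_\infty\le C\|h\|$.

Let $Y_\theta$ solve $\bar\partial Y_\theta=\mu_\theta$ with $Y_\theta=O(1/z)$ at infinity. Since $\mu_\theta$ is even, $Y_\theta$ is odd. Hence $|Y_\theta(z)|\le C\|h\||z|\log(1/|z|)$ near $0$. The function
$$h(\theta)\zeta H-Y_{\theta+\omega}\circ f+f'Y_\theta$$
is entire and bounded. It therefore equals its value at infinity,
$$-\frac2\pi\int\mu_\theta\,dA=\sum_j\beta_jh(\theta+j\omega)=:\beta(T)h(\theta),\qquad\text{where }\sum_j|\beta_j|<\infty .$$

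The effect of the perturbation $Y_{\theta+\omega}\circ f-f'Y_\theta$ on $f^{2^n}_\theta(0)$ telescopes to $Y_{\theta+2^n\omega}(z_{2^n})$, which is $O(n\lambda^n\|h\|)$. Thus
$$S_n^H(T)h=\beta(T)S_n^1(T)h+O(n\|h\|).$$
With (7), this gives $|V_n|\ge C^{-1}3.4^n\|h\|$ for large $n$. As long as $V_n$ stays outside the cone, $|V_n|\le C\,3.25^n\|h\|$. So it enters the cone within a bounded number of steps. ∎

**Proof of Theorem A.** Fix $\eta$ as in Lemma 8, and a level $m$ large enough for Lemmas 8 and 9. Since $1\le c_k\le2$, we may assume that $n$ is large. By Proposition 6, $\|c-c_*\|$ is then so small that $X_m$ is in the cone and
$$\tfrac12\|c-c_*\|\le|X_m|<\eta .$$
Until it reaches $\eta$, the norm $|X_l|$ grows at each step by a factor between $3.4$ and $9.3$. By Lemma 8 it cannot reach $\eta$ for $l\le n-n_0$. Hence $\|c-c_*\|\le2\eta\cdot3.4^{-(n-n_0-m)}$. ∎

**Proof of Theorem B.** The first assertion follows from Lemma 2 and Theorem A, applied to $c_k=c(\theta+k\omega)$.

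The additive family (1) is affinely conjugate to $c(\theta)-x^2$ with
$$c=a(a-2)/4+a\varepsilon\cos2\pi\theta .$$
For the multiplicative family, put
$$A(\theta)=a(1+\varepsilon\cos2\pi\theta),\qquad B(\theta)=\prod_{j\ge0}A(\theta+j\omega)^{2^{-j-1}}.$$
Then $B(\theta)^2=A(\theta)B(\theta+\omega)$, and the coordinate $B(\theta)(x-\frac12)$ gives
$$c(\theta)=B(\theta+\omega)\,(A(\theta)-2)/4.\tag{8}$$
If $c\equiv c_*$, then
$$4c_*(A(\theta)-2)=A(\theta)\,(A(\theta-\omega)-2)^2 .$$
For $\varepsilon\ne0$ this equates trigonometric polynomials of degrees $1$ and $3$, which is impossible.

In both families, $c$ stays away from $c_*$ as $a\to0$ or $a\to\infty$. By compactness, $\inf_a\|c-c_*\|>0$. ∎

## 7. Proof of Theorem C(a)

Pass to coordinates in which the maps are even. Put $\xi=(a-a_*,\varepsilon)$ and $X_l(\xi)=\Phi_l(\xi)-\phi_l$. Let $D_l$ be the derivative of $X_l$ at $\xi=0$, and let $e_l$ be $D_l(0,1)$ minus its mean over $\theta$.

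The dependence of the coordinates on $\varepsilon$ changes the response by $O(\alpha^l)$. So, up to an error $O(\alpha^l)$, the number $R_l$ is a constant multiple of $\operatorname{osc}_\theta e_l(\theta,0)$. By Lemma 7, $\omega$ is non-degenerate exactly when $e_l$ is eventually a non-zero vector of the cone. In that case, for large $l$,
$$R_l\asymp|e_l|,\qquad3.4\le|e_{l+1}|/|e_l|\le9.3.\tag{9}$$

**Linearization.** For every $\xi\ne0$, the vector $D_l\xi$ grows at least like $3.4^l$. This follows from (9) if $\varepsilon\ne0$, and from (Q2) otherwise. So $D_l\xi$ eventually lies in the narrow cone.

Fix a small $\eta$. By compactness of the set of directions, we can choose a level $m$ such that every $D_m\xi$ with $\xi\neq0$ is a non-zero vector of the narrow cone. We also take $m$ large enough for Lemma 8. For $\xi$ and $\xi'$ near $0$, the vectors $X_m(\xi)$, $X_m(\xi')$ and their difference are then in the cone.

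Suppose that $|X_l(\xi)|,|X_l(\xi')|\le\eta$ for $m\le l\le n$, and put $Y_l=X_l(\xi)-X_l(\xi')$. We claim that, for large $n$,
$$|Y_n-D_n(\xi-\xi')|\le\tfrac12|Y_n|.\tag{10}$$
Indeed, Lemma 7 gives
$$|X_l(\xi)|,\ |X_l(\xi')|\le3.4^{l-n}\eta,\qquad|Y_l|\le3.4^{l-n}|Y_n|.$$
Taylor's formula then gives
$$Y_{l+1}=D\mathcal R(\phi_l)Y_l+O\big(\eta\,3.4^{2(l-n)}|Y_n|\big),\qquad Y_m=D_m(\xi-\xi')+O_m\big(3.4^{-2n}|Y_n|\big).$$
An error made at level $l$ is amplified by at most $9.3^{n-l}$. Since $9.3<3.4^2$, the total error is $(O(\eta)+o(1))|Y_n|$. This proves (10).

**Upper bound.** Suppose there is a cascade cycle of period $2^{n+n_0+2}$. By Lemmas 2 and 8, $|X_l(\xi)|<\eta$ for $m\le l\le n$. By (10) with $\xi'=0$, we have $|D_n\xi|\le2\eta$. Subtracting the mean gives $|\varepsilon|R_n\le C$.

**Lower bound.** In (Q2), choose $\hat\phi$ very close to $\phi$ and just before a superstable map of period $2^j$ in the cascade. Its $2^j$-th iterate contracts an interval around $0$ into its interior. Its critical orbit has the Feigenbaum signs before time $2^j$, and the opposite sign at time $2^j$.

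Put $\xi_n=(a_n-a_*,0)$. For large $n$ we have $|X_l(\xi_n)|\le\eta/2$ for $m\le l\le n$.

By (Q2) there is $\kappa$ such that the mean of $D_l(\kappa,1)$ is bounded in $l$. So $|D_n(\kappa,1)|\le CR_n$. Consider the path
$$\xi=\xi_n+t\varepsilon(\kappa,1),\qquad0\le t\le1.$$
As long as $|X_l(\xi)|\le\eta$ for $m\le l\le n$, inequality (10) gives $|X_l(\xi)-X_l(\xi_n)|\le C|\varepsilon|R_n$ for these $l$. If $|\varepsilon|R_n$ is below a sufficiently small constant, this bound therefore persists along the whole path. In particular $\Phi_n(\xi)$ stays as close to $\hat\phi$ as we wish.

Consequently $F^{2^{n+j}}$ contracts a band around the critical circle into itself. The graph transform gives an attracting periodic family of continuous curves $x_i$, whose basin contains this band.

The curves remain disjoint along the path. Otherwise, by iterating, $x_0$ would meet some $x_i$ with $i\ne0$. If $\nu(i)\ge n$, this is excluded by closeness to $\hat\phi$. If $\nu(i)<n$, the return map of level $\nu(i)$ is close to that of $f_{a_*,0}$, and it keeps $x_0$ and $x_i$ in disjoint bands. So the curves keep their order and form a doubling cycle satisfying condition 2.

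The same closeness preserves the first $2^{n+j}$ critical signs. So every critical value has an itinerary smaller than the Feigenbaum kneading sequence. Hence so does every proper shift of the itinerary of any point. Since $f_*$ has zero entropy, kneading theory shows that the lap number of $f_\theta^N$ grows subexponentially, uniformly in $\theta$. For each $\varrho>0$, a lap contains $O(N/\varrho)$ points of an $(N,\varrho)$-separated set of bounded orbits. The fibre entropy is therefore zero, and Bowen's inequality gives condition 1.

Each of the finitely many remaining small periods is realized for small $\varepsilon$ by the same persistence argument. The two bounds, together with (9), prove (a). ∎

## 8. The exponent $\alpha^2$

On the Fourier mode $e^{2\pi i\theta}$, translation acts as multiplication by $\rho=e^{2\pi i\omega}$. Fix a level $m$ beyond which Lemma 7 applies to $D\mathcal R(\phi_l)$. Let $P_n(\omega)$ be the norm, on this mode, of the product of these derivatives from level $m$ to level $n$. On the $k$-th mode the norm is $P_n(k\omega)$.

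**Lemma 10.** *If $\omega$ is normal in base 2, then $P_n(\omega)^{1/n}\to\alpha^2$. For each $\eta>0$, the measure of $\{\omega:P_n(\omega)>(\alpha^2+\eta)^n\}$ is exponentially small in $n$.*

*Proof.* Let $\Pi$ be any product of operators as in Lemma 7, with scalar $T$. We claim that, for $V\neq0$ in the narrow cone,
$$|\Pi V|\ge\|\Pi\|\,|V|/300.\tag{11}$$
Let $|Z|=|V|/100$. Then $V+zZ$ is a non-zero vector of the cone for every complex $z$ with $|z|\le1$. So the $u$-component of $\Pi(V+zZ)$ has no zero in this disc, which gives $|u(\Pi Z)|\le|u(\Pi V)|$. Hence
$$|\Pi Z|\le|\Pi(V+Z)|+|\Pi V|\le3|\Pi V|,$$
proving (11).

For $|\rho|\le1$, let $u_j(\rho)$ be the $u$-component of $L_{\rho^{2^{j-1}}}\cdots L_{\rho^2}L_\rho1$. This function is holomorphic in the open disc and continuous on its closure. By Lemma 7 it has no zeros. Since $L_01=\alpha^2$, we have $u_j(0)=\alpha^{2j}$. By the mean value property, the continuous function $\psi_j(\omega)=\log|u_j(e^{2\pi i\omega})|$ satisfies
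$$\int_0^1\psi_j\,d\omega=j\log\alpha^2 .$$

For fixed $j$ and large $l$, the $j$ derivatives starting at level $l$ are uniformly close to those at $\phi$. By (11),
$$\log P_{l+j}(\omega)-\log P_l(\omega)=\psi_j(2^l\omega)+O(1),$$
with an absolute constant. Summing over $l$ gives, uniformly in $\omega$,
$$\frac1n\log P_n(\omega)=\frac1n\sum_{l<n}\frac{\psi_j(2^l\omega)}j+O(1/j)+O_j(1/n).$$
Take $j$ large. The first assertion follows from equidistribution of $2^l\omega$. The second follows from the standard large deviation bound for continuous observables of the doubling map. ∎

**Proof of Theorem C(b).** Fix $\eta>0$. The maps $\omega\mapsto k\omega$ preserve Lebesgue measure. By Lemma 10 and Borel–Cantelli, there is $\gamma>0$ such that, for almost every $\omega$ and all large $n$,
$$P_n(k\omega)\le(\alpha^2+\eta)^n\qquad\text{for }0<|k|\le e^{\gamma n}.$$
The Fourier coefficients of $e_m$ decay faster than any power of $k$, and $P_n\le9.3^n$. So the remaining modes contribute $o(1)$ to $e_n$. It follows that $\limsup R_n^{1/n}\le\alpha^2$ almost everywhere.

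For the lower bound, choose $k\ne0$ such that the $k$-th Fourier coefficient $H(x)$ of $\partial_\varepsilon f$ at $(a_*,0)$ is not identically zero. The $k$-th Fourier coefficient of the response is $S_n^H(e^{2\pi ik\omega})$, so its modulus is at most $R_n$.

The critical orbit is infinite and $H$ is analytic, so $H(z_j)\ne0$ for some $j$. The lowest non-zero coefficient of the sum in (6) is thus independent of $n$ for large $n$. By (Q1), the prefactor in (6) has modulus comparable to $\alpha^{2n}$. Jensen's inequality for polynomials gives
$$\int_0^1\log\big|S_n^H(e^{2\pi ik\omega})\big|\,d\omega\ge n\log\alpha^2-C.$$

The functions $\frac1n\log|S_n^H|$ are uniformly bounded above, and their upper limit is at most $\log\alpha^2$ almost everywhere. By Fatou's lemma, that upper limit equals $\log\alpha^2$ almost everywhere.

Since $\alpha^2>3.25$, for almost every $\omega$ the $k$-th mode of $e_n$ enters the cone. By (11) its norm is then comparable to $P_n(k\omega)$. Lemma 10 now gives $R_n^{1/n}\to\alpha^2$ almost everywhere, and (2) follows from part (a). ∎

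**Proof of Theorem C(c).** Write both families in the form $c(\theta)-x^2$, as in §6. In each case the first Fourier coefficient of $\partial_\varepsilon c$ at $(a_*,0)$ is non-zero. For the additive family it is $a_*/2$. By (8), for the multiplicative family it is
$$\frac{a_*}8\Big(a_*+(a_*-2)\frac{\rho}{2-\rho}\Big),\qquad\rho=e^{2\pi i\omega},$$
which is non-zero because $a_*>2$ and $|\rho/(2-\rho)|\le1$. By Lemma 9, every irrational $\omega$ is non-degenerate.

By Theorem B, for small $\varepsilon$, cascade cycles of large period occur only for $a$ near $a_*$. So no restriction on $a$ is needed.

Finally, $e_n$ contains only the modes $\pm1$, so $R_n\asymp P_n(\omega)$ by (11). For $\omega$ normal in base 2, Lemma 10 and part (a) give (2). ∎
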